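\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\title{Analytic regularity of the Szeg\H{o} and Bergman projectors\\ on pseudoconvex domains of $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every bounded pseudoconvex domain of $\C^2$ with real-analytic boundary, we determine, up to finitely many points, where the Szeg\H{o} and Bergman projectors preserve real-analyticity. Regularity fails on the closure of the weakly pseudoconvex complex-tangential curves, and holds everywhere else outside a finite set. No hypothesis is made on the way the Levi form degenerates. In the presence of a transverse symmetry the finite set is empty and the characterisation is complete.
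\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain with real-analytic boundary $X$. Near which points of $X$ does the Szeg\H{o} projector send real-analytic functions to real-analytic functions?

If $\Omega$ is strongly pseudoconvex, it does so near every point, and it is even an analytic Fourier Integral Operator \cite{Ka,De}. If the Levi form vanishes somewhere, the Szeg\H{o} kernel is still smooth off the diagonal, but it need not be analytic there \cite{CG}. The obstruction predicted by Treves \cite{Tr} is a curve of weakly pseudoconvex points which follows the complex tangent direction. Let $\cT$ be the closure of the union of these curves.

We prove that, apart from finitely many points, there is no other obstruction. \emph{The largest open subset of $X$ on which the Szeg\H{o} projector preserves analyticity is $X\setminus\cT$ minus a finite set, and the same holds for the Bergman projector} (Theorem \ref{main}). The finite set contains no point near which $X$ has a transverse symmetry. So, near a point where $X$ has the form $\im w=\varphi(z,\bar z)$, regularity holds if and only if the zeros of $\Delta\varphi$ are isolated.

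The main case is a transverse curve of weakly pseudoconvex points, across which the Levi form is an arbitrary non-negative analytic function with an isolated zero. Its complex zero set may have many branches tangent to one real direction. The homogeneous model at such a point is then itself irregular, so one cannot argue by perturbation from it. We integrate holomorphic functions along Legendrian curves which run between these branches, and we estimate the resulting Radon transforms.

\subsection{Contents of the article}

Section \ref{s2} defines the \emph{equisingular} points of $X$, shows that they fill $X\setminus\cT$ up to a finite set, and reduces both projectors to one local equation. Section \ref{s3} builds the Legendrian curves and studies the associated complex phases.

The estimates are in Section \ref{s4}. An inversion formula (Proposition \ref{inv}) recovers a holomorphic function from its Radon transforms. The local equation controls these transforms in turn (Proposition \ref{orth}). In Section \ref{s5} a rescaling argument gives analyticity at equisingular points (Theorem \ref{local}), a second one gives its failure on $\cT$, and Theorem \ref{main} follows. Section \ref{s6} draws consequences for the kernel, for $\bar\partial_b$, and for domains with symmetry.

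\subsection{Relation to earlier work}

Analytic hypoellipticity for a non-degenerate Levi form goes back to Treves \cite{Tr} and Tartakoff \cite{Ta}. Our starting point is Deleporte's article \cite{De}, which gives a complete proof of the analytic parametrix in the strongly pseudoconvex case. We extend its regularity statements in dimension two, but we do not construct a parametrix.

At weakly pseudoconvex points, the closest positive results are those of Sj\"ostrand \cite{Sj83}, Grigis--Sj\"ostrand \cite{GS} and Derridj--Tartakoff \cite{DT}. As far as we know, all earlier local results assume a non-degenerate homogeneous model or a special form of the defining function. For general sums of squares, the later conjecture of Treves in terms of symplectic strata is false \cite{ABM}; see the survey \cite{BM}.

On the negative side, Christ and Geller \cite{CG} treated the hypersurfaces $\im w=(\re z)^m$, and Christ \cite{Ch94} showed that the curves of Treves obstruct analytic hypoellipticity in dimension three. Proposition \ref{neg} uses their mechanism. We prove it in order to have the statement for both projectors; the new part of Theorem \ref{main} is the positive one. Global analytic regularity can fail too \cite{Ch96}. Tolli \cite{To} found a boundary with a single weakly pseudoconvex point on which $\bar\partial_b$ is not analytic hypoelliptic modulo its kernel, so exceptional points do occur. We do not decide which of our finitely many exceptional points are irregular.

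Three ideas are borrowed from elsewhere. Interpolation between the roots of a Weierstrass polynomial goes back to Whitney \cite{Wh}. Our seminorms are an elementary substitute for the deformed weights of Sj\"ostrand \cite{Sj82}. Deriving an estimate from a Liouville theorem by rescaling is standard, see \cite{Si}.

\section{The boundary near a degenerate curve}\label{s2}

Throughout, $\Omega\subset\C^2$ is bounded and pseudoconvex, and $X=\partial\Omega$ is a real-analytic hypersurface. It contains no germ of complex curve \cite{DF}, and CR distributions on $X$ extend locally to holomorphic functions on $\Omega$ \cite{BF,BER}. We write $S$ for the Szeg\H{o} projector associated with any positive real-analytic density on $X$, and $P$ for the Bergman projector.

\subsection{Treves curves and equisingular points}

\begin{defn}
The projector $S$ is \emph{regular} on an open set $V\subset X$ if, whenever $G\in L^2(X)$ is real-analytic near a point of $V$, so is $SG$. The projector $P$ is regular on $V$ if, whenever $G\in L^2(\Omega)$ extends real-analytically across a point of $V$, so does $PG$.
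\end{defn}

\begin{defn}
Let $W\subset X$ be the zero set of the Levi form. A \emph{Treves curve} is a non-constant real-analytic arc in $W$ which is everywhere complex-tangential. The closure of the union of the Treves curves is denoted by $\cT$.
\end{defn}

In local holomorphic coordinates, $\Omega=\{\rho>0\}$ with $\rho=\im w-\varphi(z,\bar z,\re w)$, where $\varphi$ vanishes to second order at $0$. The complexification $\widetilde X$ has coordinates $(z,\tilde z,t)$, and on it $w=t+i\varphi$ and $\tilde w=t-i\varphi$. Put
\[
L=\partial_z+\frac{i\varphi_z}{1-i\varphi_t}\partial_t,\qquad
\bar L=\partial_{\tilde z}-\frac{i\varphi_{\tilde z}}{1+i\varphi_t}\partial_t,\qquad
[\bar L,L]=2i\lambda\partial_t .
\]
Then $L$ annihilates $\tilde z,\tilde w$, and $\bar L$ annihilates $z,w$. The Levi function $\lambda$ is non-negative on $X$, and
\begin{equation}\label{levi}
\bar LLw=2i\lambda(1+i\varphi_t),\qquad L\bar L\tilde w=-2i\lambda(1-i\varphi_t).
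\end{equation}
We often use polar coordinates $z=xe^{i\vartheta}$, $\tilde z=xe^{-i\vartheta}$. A \emph{monomial} is a function $x^{k/n}a(x^{1/n},t)$, where $k\geq0$ and $n\geq1$ are integers and $a$ is real-valued and real-analytic with $a(0,0)\neq0$.

\begin{defn}\label{equi}
A point of $X$ is \emph{equisingular} if it is the origin of coordinates in which:
\begin{enumerate}
\item $\varphi(z,0,t)=\varphi(0,\tilde z,t)=0$;
\item $\lambda=x^{m-2}\lambda_1(x,\vartheta,t)$ for some $m\geq2$, with $\lambda_1$ analytic and $\lambda_1(0,\cdot,0)\not\equiv0$;
\item near each real zero of $\lambda_1(0,\cdot,0)$, the function $\lambda_1$ is a unit times $\prod_j((\vartheta-p_j)^2+q_j^2)$. Here the $p_j$ are real-valued and analytic in $(x^{1/n},t)$, the $q_j$ are positive monomials, and each $p_i-p_j$ is zero or a monomial.
\end{enumerate}
\end{defn}

At such a point $m$ is even and $\varphi=\varphi_0(z)+O(|z|^m(|z|+|t|))$, where $\varphi_0$ is a homogeneous polynomial of degree $m$, subharmonic and not harmonic.

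A \emph{transverse symmetry} is a real-analytic infinitesimal CR automorphism which is transverse to the complex tangent.

\begin{prop}\label{finite}
All but finitely many points of $X\setminus\cT$ are equisingular. A point of $X\setminus\cT$ near which $X$ has a transverse symmetry is equisingular.
\end{prop}

\begin{proof}
Let $\gamma$ be a real-analytic curve in $X$, defined near $t=0$, with $\gamma'(t)$ transverse to the complex tangent for small $t\neq0$. Write $X$ as $z_2=\Theta(z_1,\bar z_1,\bar z_2)$. The map
\[
(z,w)\mapsto\Big(\gamma_1(w)+z,\ \Theta\big(\gamma_1(w)+z,\overline{\gamma(\bar w)}\big)\Big)
\]
is holomorphic near $0$, and it is a chart near $(0,t)$ whenever $\gamma'(t)$ is transverse. Up to the sign of $w$, this chart has the form above. The Segre variety of $(0,t)$ is $\{w=t\}$, which is condition 1. In particular, strongly pseudoconvex points are equisingular, with $m=2$. By the implicit function theorem, the Taylor coefficients of $\varphi$ and $\lambda$ in $(z,\tilde z)$ are meromorphic at $t=0$.

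Suppose that, for small $t>0$, the set $W$ coincides with $\gamma$ near $\gamma(t)$. We claim that $\gamma(t_0)$ is equisingular for all small $t_0>0$. Let $\mathbb K$ be the algebraically closed field of convergent Puiseux series in $t$. A non-zero element of $\mathbb K$ has no small positive zero. Let $m-2$ be the generic order of vanishing of $\lambda$ along $\gamma$. Then $\lambda_1(0,\cdot,t)$ is a trigonometric polynomial with coefficients in $\mathbb K$. For small $t>0$ its zeros $\vartheta_0(t)$ have constant multiplicities, and each is always real or never real.

For a real zero, take the Weierstrass polynomial of $\lambda_1$ in $\vartheta-\vartheta_0(t)$, with roots $y_i$. Form the monic polynomial whose roots are all the $y_i+y_j-y_k-y_l$. The coefficients of both polynomials have Taylor series in $\mathbb K[[x]]$. Near $(0,t_0)$, the lowest non-zero coefficient of the second one is therefore a power of $x$ times a unit. So distinct roots $y_i$ do not meet over $\{x\neq0\}$, and they are holomorphic in $(x^{1/n},t)$ for some $n$. Each non-zero $y_i+y_j-y_k-y_l$ divides a power of $x$. For real $x>0$ and real $t$ the roots are not real, so they form conjugate pairs. This is condition 3, and the claim follows.

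Now stratify the compact analytic set $W$ into finitely many semianalytic points, arcs and surfaces. A surface is not a complex curve, so on a dense subset it meets the complex tangent along a line field. Its closure thus lies in $\cT$. An arc which is not contained in $\cT$ is transverse outside a finite set, and the claim applies to its half-branches at each point of its closure. By compactness, only finitely many of its points are not equisingular.

With a transverse symmetry we may take $\varphi$ independent of $t$ and without pure terms. If $0$ is a non-isolated zero of $\Delta\varphi$, then $W$ has dimension $2$ at the origin, which lies in $\cT$. If it is an isolated zero, some point of the $t$-axis is equisingular, hence all are.
\end{proof}

\subsection{A local equation for both projectors}

Call a distribution near $0\in X$ \emph{upper} if its analytic wave front set lies in $\{\tau>0\}$, where $\tau$ is dual to $t$. Equivalently, it is the boundary value of a holomorphic function of tempered growth in a wedge around the direction $\im t>0$ \cite[\S8.4]{Ho}. We use the same letter for this function. If $F$ is holomorphic and tempered on $\Omega$, then
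\[
f(z,t)=F\big(z,t+i\varphi(z,\bar z,t)\big)
\]
is upper, and $\bar Lf=0$.

Let $g$ be $C^1$ on $\overline\Omega$ near $0$. In the Szeg\H{o} case, take $G\in L^2(X)$ equal to $g$ near $0$, and let $F$ be the holomorphic extension of $SG$. In the Bergman case, take $G\in L^2(\Omega)$ and a holomorphic $F$ such that, near $0$,
\[
G\,\dd z_1\wedge\dd z_2=\partial_wg\;\dd w\wedge\dd z,\qquad
PG\,\dd z_1\wedge\dd z_2=\partial_wF\;\dd w\wedge\dd z .
\]
In both cases, every $G$ which is analytic near $0$ arises from an analytic $g$.

\begin{prop}\label{red}
There are a real-analytic function $J$ with $J(0)\neq0$ and a distribution $u$ such that $Lu=J(f-g)$ on $X$ near $0$. If $g|_X$ is upper, then $u$ can be chosen upper.
\end{prop}

\begin{proof}
The operator $\bar\partial_b$ has closed range \cite{Ko,BS}, so $SG-G$ is in the range of $\bar\partial_b^*$. Locally $\bar\partial_b^*$ is a non-vanishing multiple of $L$ plus a term of order zero. An analytic integrating factor removes this term, which settles the Szeg\H{o} case.

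In the Bergman case, $G-PG$ is in the range of $\bar\partial^*$ \cite{Ho65}. Hence $(G-PG)1_\Omega\,\dd z_1\wedge\dd z_2=\partial A$ for an $L^2$ form $A$ of type $(1,0)$ supported in $\overline\Omega$. Both $F$ and $\partial_wF$ are in $L^2$ near $0$. So $A'=(g-F)1_\Omega\,\dd z-A$ satisfies
\[
\partial A'=(g-f)\,\delta(\rho)\,\partial\rho\wedge\dd z .
\]
In $\Omega$, near $0$, we have $A'=\partial v$ with $v\in L^2$ \cite{Ho65}. After subtracting $\partial(v1_\Omega)$ we may assume that $A'=A_1\partial\rho+A_2\dd z$ is supported in $X$.

Let $(L',L)$ be the commuting frame dual to $(\partial\rho,\dd z)$. The field $L'$ raises the transverse order of a distribution supported in $X$ by exactly one. Subtracting $\partial$ of such a distribution, we can therefore arrange that $A_1=u\,\delta(\rho)$. The equation $L'A_2-LA_1=(g-f)\delta(\rho)$ then forces $A_2=0$ and $Lu=f-g$.

If $g$ is upper, the analytic wave front set of $u$ avoids $\{\tau=0\}$ \cite[Theorem 8.6.1]{Ho}. Write $u=u_++u_-$, with wave front sets in $\{\pm\tau>0\}$. The wave front set of $Lu_-$ lies in both half-spaces, so $Lu_-$ is analytic. By the Cauchy--Kovalevskaya theorem we may replace $u_-$ by an analytic function.
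\end{proof}

\subsection{The homogeneous model}

For $\theta\in\R$, define $a_\theta\in\C$ by $ma_\theta z^{m-1}=2i\partial_z\varphi_0$ on the ray $\arg z=\theta$.

\begin{lem}\label{peak}
There is $c>0$ such that
\begin{equation}\label{supp}
\varphi_0(z)-\im(a_\theta z^m)\geq c|v|^m|z|^m\qquad\text{if }\arg z=\theta+v,\ |v|\leq1/m .
\end{equation}
For each $z_0\neq0$ there is a polynomial $Q(z)$ with $\im Q(z_0)=\varphi_0(z_0)$ such that, on the disc $\Delta_{z_0}=\{|z-z_0|\leq|z_0|/2m\}$,
\[
|Q|\leq C|z_0|^m,\qquad \varphi_0-\im Q\geq c|z-z_0|^m .
\]
\end{lem}

\begin{proof}
The left side of \eqref{supp} vanishes to second order on the ray. Writing its Laplacian in polar coordinates, we find that it equals
\[
\frac4m|z|^m\int_0^v\sin(m(v-v'))\,\lambda_1(0,\theta+v',0)\,\dd v' .
\]
The zeros of $\lambda_1(0,\cdot,0)$ have order at most $m-2$, and \eqref{supp} follows. Since $m$ is even, $\re(\xi^m)\geq\frac12|\xi|^m-C|\im\xi|^m$. So $Q=a_\theta z^m-ic'(e^{-i\theta}(z-z_0))^m$ works, with $\theta=\arg z_0$ and $c'$ small.
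\end{proof}

\begin{lem}\label{liou}
Let $\phi$ be a subharmonic, non-harmonic polynomial on $\C$, and $D=\partial_z-\partial_z\phi$. There is $c_1>0$ such that $D^*Du=0$ and $|u|\leq Ce^{c_1|z|}$ imply $u=0$.
\end{lem}

\begin{proof}
For compactly supported $v$, integration by parts and the diamagnetic inequality give $4\|Dv\|_2^2\geq\|\nabla|v|\|_2^2+\int\Delta\phi\,|v|^2$. On every unit square, the polynomial $\Delta\phi$ exceeds a fixed positive constant on a set of fixed area. The Poincar\'e inequality thus gives $\|Dv\|_2\geq c\|v\|_2$. If $D^*Du=0$ and $\chi$ is real, Lipschitz and compactly supported, then $\|D(\chi u)\|_2=\|u\,\partial_z\chi\|_2$. Let $\chi$ tend to $e^{-2c_1|z|}$, with $c_1<c$.
\end{proof}

\section{Legendrian curves and their phases}\label{s3}

Until the end of Section \ref{s51} the origin is equisingular. We use parameters
\[
\beta,\quad\delta,\quad\delta_1,\quad\kappa,\quad\eps,\quad h,\quad1/N,
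\]
each sufficiently small in terms of those before it. The constant in $O(\beta)$ depends only on $X$. The symbol $o(1)$ denotes a quantity which tends to $0$ with $\kappa$, for fixed $\beta,\delta,\delta_1$.

\subsection{A family of curves adapted to the Levi form}

Take the distinct functions $p_j$ attached to all real zeros of $\lambda_1(0,\cdot,0)$, and list them in increasing order for $x>0$ as $(\vartheta_l)_{l\in\mathbb Z}$. If there is no zero, put $\vartheta_l=2\pi l$. For $l\leq\zeta\leq l+1$ set
\[
\vartheta_\zeta=(l+1-\zeta)\vartheta_l+(\zeta-l)\vartheta_{l+1},\qquad
\theta_\zeta=\vartheta_\zeta(0,0),\qquad
\lambda_\zeta(x,t)=\lambda|_{\vartheta=\vartheta_\zeta(x,t)} .
\]
The map $\zeta\mapsto\theta_\zeta$ is continuous, non-decreasing and onto $\R$. By periodicity we may keep $\zeta$ and $\vartheta$ bounded. Then $\lambda$ is a positive unit times a finite product $x^{m-2}\prod_j((\vartheta-p_j)^2+q_j^2)$.

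No $p_j$ lies strictly between $\vartheta_l$ and $\vartheta_{l+1}$. So, up to sign, each of $\vartheta_\zeta-p_j$, $q_j$ and $\partial_\zeta\vartheta_\zeta$ is a combination with non-negative coefficients of finitely many fixed positive monomials. If $a$ is one of these functions or $\lambda_\zeta$, it follows that, uniformly in $\zeta$,
\begin{equation}\label{mod}
|x\partial_xa|+|\partial_ta|\leq C|a|,\qquad |a(x',0)|\leq C|a(x'',0)|\quad(0<x'<x'').
\end{equation}
The first inequality holds for complex $x,t$ with $|x|$, $|\arg x|$ and $|t|$ small. Fix an integer $E$ such that $q_j(x,0)$ and $\lambda_\zeta(x,0)$ are at least $x^{E-4}$ for small $x>0$, and put $b=\kappa^{2E-1}$.

For $0\leq\eta\leq1$, consider the complex surface in $\widetilde X$ given by
\[
\vartheta=\vartheta_\zeta(x,t)+i\eta x^E .
\]
The curves in this surface which are tangent to the span of $L,\bar L$ solve a holomorphic differential equation for $t$ in the variable $x^{1/n}$. For $|Z|<\kappa$, take the solution whose value at $x=0$ is $t=Z^\flat:=Z+i(1-\eta)b$. Along it we write
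\[
w=H(z,Z),\qquad\tilde w=\tilde H(\tilde z,Z),\qquad\tilde z=\sigma(z,Z),
\]
omitting the indices $\zeta,\eta$ when possible. These functions are holomorphic in $Z$ and in $z^{1/n}$ or $\tilde z^{1/n}$. Since $\partial_zH=Lw$ along the curve,
\begin{equation}\label{H}
H=Z^\flat+a_{\theta_\zeta}z^m+O\big(|z|^m(|z|^{1/n}+|Z^\flat|)\big),\qquad\partial_ZH=1+O(|z|^m).
\end{equation}
The same holds for $\tilde H$, with $\bar a_{\theta_\zeta}$. Moreover $\sigma=ze^{-2i\theta_\zeta}(1+o(1))$ and $z\partial_z\sigma=\sigma(1+o(1))$.

For $\eta=0$ and $Z^\flat=0$ the curve is real. Its $z$-component $\gamma_\zeta(x)$, $0\leq x\leq\kappa$, is an arc with $|\gamma_\zeta(x)|=x$ and $\arg\gamma_\zeta=\theta_\zeta+o(1)$. We work in the sectors
\[
A_k=A_k(\zeta)=\{0<|z|\leq2k\kappa,\ |\arg z-\theta_\zeta|\leq k\beta\}.
\]

\begin{lem}\label{var}
Let $z\in A_4$, $|Z|<\kappa$, and put
\[
\mathfrak m_\zeta(x)=4\int_0^xs\,(\lambda_\zeta\,\partial_\zeta\vartheta_\zeta)(s,0)\,\dd s,\qquad
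\mathfrak n_\zeta(x)=4\int_0^xs^{E+1}\lambda_\zeta(s,0)\,\dd s\geq cx^{2E-2}.
\]
\begin{enumerate}
\item The function $\mu=\partial_\zeta H/\partial_ZH$ satisfies $\mu=(1+O(\beta))\mathfrak m_\zeta(|z|)$ and $|z\partial_z\mu|\leq C\mathfrak m_\zeta(|z|)$. If $\pm(\arg z-\theta_\zeta)\geq\beta$, then $\pm\im\mu\geq c\beta|\mu|$.
\item The function $\mu=\partial_\eta H/\partial_ZH$ satisfies $\mu=-ib+i(1+O(\beta))\mathfrak n_\zeta(|z|)$ and $|z\partial_z\mu|\leq C\mathfrak n_\zeta(|z|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s$ be $\zeta$ or $\eta$, and let $\dot\vartheta$ be $\partial_\zeta\vartheta_\zeta$ or $ix^E$ accordingly. We have $\tilde z=ze^{-2i\vartheta}$ and $x\partial_x\vartheta_\zeta=o(1)$. So when $s$ varies at fixed $(z,w)$, the point of the surface moves with velocity $-2i\tilde z\dot\vartheta(1+o(1))\bar L$. Differentiating $\partial_zH=Lw$ in $s$ and in $Z$, and using \eqref{levi}, we get
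\[
z\partial_z\mu=4x^2\lambda\,\dot\vartheta\,(1+o(1)).
\]
At $z=0$, $\mu$ equals $0$ or $-ib$. Also $\lambda=\lambda_\zeta(1+o(1))$, because $x^E/q_j=o(1)$. Integration along rays and \eqref{mod} give the formulas for $\mu$, and show that $|z\partial_z\mu|$ is comparable to $\mathfrak m_\zeta$ or $\mathfrak n_\zeta$.

In case 1, $\im\mu=o(1)\mathfrak m_\zeta$ on the ray $\arg z=\theta_\zeta$. The derivative of $\im\mu$ with respect to $\arg z$ is $\re(z\partial_z\mu)\geq c\,\mathfrak m_\zeta$. This gives the sign of $\im\mu$.
\end{proof}

\subsection{Positivity of the phases}

The hypersurface $\mathcal H_Z=\{\tilde w=\tilde H(\tilde z,Z)\}$ of $\widetilde X$ has coordinates $(z,\tilde z)$. The field $L$ is tangent to it, and equals $\partial_z$ in these coordinates. On $\mathcal H_Z$ we define a coordinate $\alpha$ and a phase $\psi(z,\alpha,Z)$ by
\[
\tilde z=\sigma(ze^{-2i\alpha},Z),\qquad w=H(z,Z+\psi).
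\]
At the points where $\tilde z=\bar z$ and $z=\gamma_\zeta(x)e^{iv}$, the coordinate $\alpha$ takes the value
\begin{equation}\label{areal}
\alpha^{\R}(z,Z)=v(1+o(1))+O(\eta x^E+|Z^\flat|).
\end{equation}
For real $v$ put, with all functions evaluated at $t=0$,
\[
B(x,v)=8x^2\int_0^v(v-v')\,\lambda|_{\vartheta=\vartheta_\zeta+v'}\,\dd v',\qquad
\hat B(x,v)=v^2x^m\prod_j\big(|\vartheta_\zeta-p_j|+q_j+|v|\big)^2 .
\]
These two functions are comparable. Indeed, for a fixed proportion of the $v'$ between $0$ and $v/2$, each factor of $\lambda$ is comparable to the corresponding factor of $\hat B$.

\begin{lem}\label{phase}
Let $|Z|<\kappa$.
\begin{enumerate}
\item For $z\in A_3$ and complex $|\alpha|\leq\beta$ we have $|\psi|\leq C\hat B(|z|,|\alpha|)$. If $\alpha$ is real, then $\psi=i(1+O(\beta))B(|z|,\alpha)$.
\item Let $z=\gamma_\zeta(x)e^{iv'}$, where $v'$ is between $0$ and $v$, and $|v|\leq2\delta$. Suppose that $|\alpha-v|\leq\beta|v|+C(x^E+|Z^\flat|)$. Then
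\begin{equation}\label{depth}
\rho\big(z,H(z,Z+\psi)\big)\geq\im Z-Cx^m|Z|+\tfrac14\big(x^{2E-1}+(1-\eta)b\big).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
On $\mathcal H_Z$ we have $\partial_{\tilde z}w=\frac{1+i\varphi_t}{1-i\varphi_t}(\partial_{\tilde z}\tilde H-\bar L\tilde w)$. The last factor vanishes on the curve $\tilde z=\sigma(z,Z)$, and its $z$-derivative is given by \eqref{levi}. Hence
\[
\psi=2i\int_{\sigma(z)}^{\tilde z}\int_{\sigma^{-1}(\tilde z_1)}^{z}\lambda\,(1+o(1))\,\dd z_1\,\dd\tilde z_1
=8i\int_0^\alpha\!\!\int_0^{\alpha_1}x^2\lambda\,(1+o(1))\,\dd\alpha_2\,\dd\alpha_1 ,
\]
where $\tilde z_1=\sigma(ze^{-2i\alpha_1})$ and $z_1=ze^{2i(\alpha_2-\alpha_1)}$. At the point of integration, $x=|z|(1+O(\beta))$. By \eqref{mod}, we also have $q_j=q_j(|z|,0)(1+O(\beta))$ and
\[
\vartheta-p_j=(1+O(\beta))(\vartheta_\zeta-p_j)(|z|,0)+(1+o(1))\alpha_2+O(|z|^E).
\]
Inserting this in the product formula for $\lambda$ gives the upper bound. For real $\alpha$ it gives $\psi=iB+O(\beta)\hat B$. This proves item 1.

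For item 2, let $H^0(z)$ be the function $H$ for $\eta=0$ and $Z^\flat=0$. In that case $\tilde w=\overline{H^0(z)}$ when $\tilde z=\bar z$. The relation $w-\tilde w=2i\varphi$ at this point, with item 1 and \eqref{areal}, yields
\[
\rho(z,H^0(z))=-\tfrac12(1+O(\beta))B(x,v').
\]
In general, item 1 and Cauchy's estimate in $\alpha$ give
\[
\psi=i(1+O(\beta))B(x,v)+C_\beta\,O\big(x^m(x^E+|Z^\flat|)^2\big).
\]
By \eqref{H} and Lemma \ref{var},
\[
H(z,Z+\psi)-H^0(z)=(1+O(x^m))(Z^\flat+\psi)+i\eta(1+O(\beta))\mathfrak n_\zeta(x).
\]
Finally $\rho(z,w+\xi)=\rho(z,w)+\im\xi+O(x^m|\xi|)$. The terms containing $B$ have a non-negative sum, since $B(x,v')\leq B(x,v)$. The other terms give \eqref{depth}, because $b\geq x^{2E-1}$ and $\mathfrak n_\zeta\geq cx^{2E-2}$.
\end{proof}

Distinguishing the cases $x^{2E}\geq|Z|$ and $x^{2E}<|Z|$, we see that the right side of \eqref{depth} is at least $\im Z-|Z|^{1+1/2E}$. It is therefore positive on
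\[
\cV=\{|Z|<\kappa,\ \im Z>|Z|^{1+1/2E}\}.
\]

\section{Radon transforms in analytic regularity}\label{s4}

A function holomorphic on $\cV$ extends across $0$ if its Taylor series at $ih$ has radius of convergence larger than $h$. We first introduce seminorms which test this, and then apply them to integrals along the curves of Section \ref{s3}.

\subsection{Truncated analytic seminorms}

Put $\Lambda=N/h$, $K=\{|Z-ih|\leq h/2\}$, and
\[
d(Z)=\im Z+\eps h\big(\tfrac1{100}-|Z/h-i|^2\big).
\]
For $g$ holomorphic near $K$, define
\[
\ell_{j,Z}(g)=8^{j-N}d(Z)^j\frac{g^{(j)}(Z)}{j!},\qquad
\|g\|=\max_{0\leq j\leq N,\ Z\in K}|\ell_{j,Z}(g)| .
\]
The functional $\ell_{j,Z}$ is \emph{central} if $j\geq N/2$ and $|Z-ih|\leq h/4$. Its \emph{frequency} is then $\tau=j/\im Z\in[\frac25\Lambda,\frac43\Lambda]$.

A quantity is \emph{negligible} if it is $O(N^{-\infty})$ for fixed $\eps,h$. A family of functions is \emph{admissible} if it is holomorphic on $\cV$ and bounded by a power of $N$ on each compact subset. In this section, constants $C,c$ do not depend on $\kappa,\eps,h,N$. We write $\preceq$ for an inequality which holds up to a negligible term, uniformly in all auxiliary parameters.

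\begin{lem}\label{norm}
\begin{enumerate}
\item We have $\|g\|\leq(2/3)^N\sup_{|Z|<4h}|g|$ and $\|ag\|\leq2\|g\|\sup_{|Z|<30h}|a|$, for functions holomorphic on the discs indicated.
\item If $\ell$ is central, $N\geq\eps^{-2}$ and $|\xi|\leq1/(\eps\Lambda)$, then
\[
|e^{-i\tau\xi}\ell(g(\cdot+\xi))-\ell(g)|\leq C\eps\Lambda|\xi|\,\|g\| .
\]
In particular $\ell(g')=i\tau\ell(g)+O(\eps\Lambda)\|g\|$.
\item Let $g$ be admissible, $|\xi|\leq\kappa/2$ and $\im\xi\geq(\eps+2|\xi|^{1/2E})|\xi|-\eps h/100$. Then the non-central functionals of $g(\cdot+\xi)$ are negligible. With $s=\im\xi-\eps|\xi|$,
\[
\|g(\cdot+\xi)\|\preceq\max(e^{-\Lambda s/4},e^{-3\Lambda s})\,\|g\| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Item 1 follows from Cauchy's estimates and the identity
\begin{equation}\label{leib}
\ell_{j,Z}(ag)=\sum_{k\leq j}(8d(Z))^k\frac{a^{(k)}(Z)}{k!}\,\ell_{j-k,Z}(g).
\end{equation}
If $Z$ and $Z+\xi$ lie in $K$, then
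\begin{equation}\label{ratio}
|\ell_{j,Z}(g(\cdot+\xi))|\leq\Big(\frac{d(Z)}{d(Z+\xi)}\Big)^j\|g\|,\qquad
|d(Z+\xi)-d(Z)-\im\xi|\leq\eps|\xi| .
\end{equation}
In item 2, the holomorphic function $\xi\mapsto e^{-i\tau\xi}\ell(g(\cdot+\xi))$ is thus bounded by $\exp(C\eps\Lambda|\xi|+C\Lambda^2|\xi|^2/N)\|g\|\leq C\|g\|$. The Schwarz lemma concludes.

In item 3, the disc with centre $Z+\xi$ and radius $R=\im Z+\eps\min(|\xi|,h)-\eps h/50$ stays in a fixed compact subset of $\cV$. We always have $d(Z)\leq2R$. We have $d(Z)\leq(1-c\eps)R$ if $|Z-ih|\geq h/4$ or $|\xi|\geq h/4$. By Cauchy's estimates, $\ell_{j,Z}(g(\cdot+\xi))$ is negligible unless $\ell_{j,Z}$ is central and $|\xi|\leq h/4$. In that case \eqref{ratio} applies.
\end{proof}

\begin{lem}\label{comp}
Let $\phi\mapsto g_\phi$ be a linear map on a Banach space, whose unit ball is sent to an admissible family with $\|g_\phi\|\leq M$. Let $\phi(Z)$, with values in the unit ball, and $\psi(Z)$ be holomorphic for $|Z|<30h$. Suppose that $\psi$ stays within distance $C_0/\Lambda$ of
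\[
\xi_0+\{\im\xi\geq c_0|\xi|,\ a\leq|\xi|\leq\kappa/10\},
\]
where $a\geq0$, $\xi_0$ is real with $|\xi_0|\leq1/(\eps\Lambda)$, and $c_0,C_0>0$ are fixed before $\kappa$. Then
\[
\big\|g^{(k)}_{\phi(Z)}(Z+\psi(Z))\big\|\preceq C\Lambda^ke^{-c\Lambda a}M,\qquad k=0,1,
\]
where $C,c$ depend only on $c_0,C_0$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the boundary of the $(C_0+1)/\Lambda$-neighbourhood of this set. The function to estimate is
\[
\frac1{2\pi i}\int_\Gamma\frac{g_{\phi(Z)}(Z+\xi)}{(\xi-\psi(Z))^{k+1}}\,\dd\xi .
\]
Identity \eqref{leib} also holds for the vector-valued factor $\phi(Z)(\xi-\psi(Z))^{-k-1}$.With item 3 of Lemma \ref{norm}, it bounds the integrand by $C\Lambda^{k+1}e^{-c\Lambda|\xi-\xi_0|}M$. It remains to integrate.
\end{proof}

\subsection{An inversion formula}

Let $F$ be holomorphic on $\Omega$ near $0$. For $y>0$ put $\omega_y(z)=\min(|z|/y,y/|z|)$. A \emph{window on $A_k$} is a continuous function $\phi$ on $A_k$, holomorphic inside, with $|\phi|\leq\omega_y$ for some $y$. Define
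\[
\cR_{\zeta,\eta}[\phi](Z)=\int_{\gamma_\zeta}F\big(z,H_{\zeta,\eta}(z,Z)\big)\,\phi(z)\,\dd z .
\]
By \eqref{depth} with $\alpha=v=0$, these functions form an admissible family. Let $M_k<\infty$ be the supremum of $\|\cR_{\zeta,\eta}[\phi]\|$ over all $\zeta,\eta$ and all windows on $A_k(\zeta)$.

The inequality $M_2\leq M_1$ is trivial. Its converse, which regains the analyticity of the windows, is the reason for using a whole family of curves.

\begin{prop}\label{inv}
\begin{enumerate}
\item We have $M_1\preceq C_\beta M_2$, where $C_\beta$ does not depend on $\delta,\delta_1$.
\item For $|z|\leq\kappa/2$, we have $|z|\,\|f(z,\cdot+\tfrac i4\delta_1|z|^m)\|\preceq CM_2$.
\item Given $R$, for $\eps,h$ small enough and $\Lambda|z|^m\leq R$, we have
\[
\|f(z,\cdot)\|\preceq C\Lambda^{1/m}(1+\Lambda|z|^m)M_2,
\]
where $C$ does not depend on $R$.
\end{enumerate}
\end{prop}

\begin{proof}
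Let $s$ be one of the parameters $\zeta,\eta$, the other being fixed, and let $\mu$ be as in Lemma \ref{var}. Given $(z,w)$, define $Z_s$ by $H_s(z,Z_s)=w$, and put
\[
k(z',z)=\frac1{2\pi i}\,\frac{z\,e^{-\log^2(z'/z)}}{z'-z},\qquad I_s=\cR_s[k(\cdot,z)](Z_s).
\]
The chain rule and Cauchy's theorem give $\partial_sZ_s=-\mu(z,Z_s)$ and
\begin{equation}\label{deriv}
\partial_sI_s=D_s+T_s,\qquad
D_s=\cR_s\big[(\mu(\cdot,Z_s)-\mu(z,Z_s))\,k(\cdot,z)\big]'(Z_s).
\end{equation}
Here $T_s=F(e,H_s(e,Z_s))\,k(e,z)\,\partial_se$ comes from the endpoint $e=\gamma_\zeta(\kappa)$.

The pole of $k$ cancels in $D_s$. The functions $\mathfrak m_\zeta,\mathfrak n_\zeta$ grow at most like a fixed power, and $k$ decays faster than any power of $|z'/z|^{\pm1}$. So the function in brackets is $C\mathfrak m_\zeta(|z|)$, respectively $C\mathfrak n_\zeta(|z|)$, times a window on $A_2$. In each use below, $w$ depends on a variable $|Z|<30h$, the difference $Z_s-Z$ satisfies the hypothesis of Lemma \ref{comp}, and $z$ stays away from $e$. Then $T_s$ is negligible, by \eqref{depth} at $x=\kappa$ and item 1 of Lemma \ref{norm}.

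\emph{Item 1.} For a window $\phi$ on $A_1(\zeta)$, Cauchy's formula gives
\[
\cR_{\zeta,\eta}[\phi]=-\int_{\partial A_1}\phi(z)\,\cR_{\zeta,\eta}[k(\cdot,z)]\,\frac{\dd z}z .
\]
As $\int\omega_y|\dd z/z|\leq C$, it suffices to bound $\|\cR_{\zeta,\eta}[k(\cdot,z)]\|$ for $z\in\partial A_1$. Take $w=H_{\zeta,\eta}(z,Z)$.

Suppose that $\arg z=\theta_\zeta+\beta$. Let $s$ decrease from $\zeta$ to a value $\zeta_-$ with $\theta_{\zeta_-}=\theta_\zeta-2\beta$. By Lemma \ref{var}, $Z_s-Z$ stays in the cone $\im\xi\geq c\beta|\xi|$, and its modulus is comparable to $a(s)=\int_s^\zeta\mathfrak m_{s'}(|z|)\dd s'$. Lemma \ref{comp} gives
\[
\int_{\zeta_-}^\zeta\|D_s\|\,\dd s\preceq C_\beta M_2\int_{\zeta_-}^\zeta\Lambda|a'(s)|\,e^{-c_\beta\Lambda a(s)}\,\dd s\leq C'_\beta M_2 .
\]
Moreover $k(\cdot,z)$ is $C_\beta$ times a window on $A_2(\zeta_-)$, so $\|I_{\zeta_-}\|\preceq C_\beta M_2$. Integrating \eqref{deriv} gives the bound. If $\arg z=\theta_\zeta-\beta$, let $s$ increase instead.

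Suppose that $|z|=2\kappa$. Let $s$ decrease from $\eta$ to $0$. Since $b=o(1)\mathfrak n_\zeta(2\kappa)$, we have $Z_s-Z=i(1+O(\beta))(\eta-s)\mathfrak n_\zeta(2\kappa)$, and the integral of $D_s$ is bounded as before. The final term $I_0$ is negligible, thanks to the term $(1-\eta)b$ in \eqref{depth}.

\emph{Items 2 and 3.} Take $\eta=1$ and $w=t+i\varphi(z,\bar z,t)$. Choose $\zeta_\pm$ with $\theta_{\zeta_\pm}=\arg z\pm3\beta$. Apply \eqref{deriv} to $F-F(z,w)$, for which the integrand has no pole. The arcs $\gamma_{\zeta_\pm}$ and the circle of radius $\kappa$ enclose $z$, so the residue theorem gives
\begin{equation}\label{radon}
z\,f(z,t)=I_{\zeta_-}-I_{\zeta_+}+\int_{\zeta_-}^{\zeta_+}(D_\zeta+T_\zeta)\,\dd\zeta .
\end{equation}
Here $\int\mathfrak m_\zeta(|z|)\dd\zeta\leq C|z|^m$. By \eqref{H},
\[
Z_\zeta=t+\big(i\varphi_0(z)-a_{\theta_\zeta}z^m\big)+O\big(|z|^m(|z|^{1/n}+|t|)\big),
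\]
and the term in parentheses has non-negative imaginary part by \eqref{supp}.

If $t=Z+\frac i4\delta_1|z|^m$, Lemma \ref{comp} applies with $c_0=c\delta_1$ and $a=c\delta_1|z|^m$. It bounds \eqref{radon} by $C(1+\Lambda|z|^m)e^{-c\Lambda|z|^m}M_2$, which proves item 2.

If $t=Z$ and $\Lambda|z|^m\leq R$, Lemma \ref{comp} applies with $c_0=\frac12$, $C_0=1$, $a=0$ and $\xi_0=-\re(a_{\theta_\zeta}z^m)$. This proves item 3 when $\Lambda|z|^m\geq1$. For smaller $z$, use Cauchy's formula for $F(\cdot,w)$ on the circle $|z'|=2\Lambda^{-1/m}$. There $F(z',w)=f(z',Z+O(1/\Lambda))$, and Lemma \ref{comp} applies once more.
\end{proof}

\subsection{The estimate given by the equation}

Assume now that $Lu=Jf$ for small $z,t$ with $\im t>0$, where $u(z,t)$ is smooth, holomorphic in $t$, and $J$ is analytic with $J(0)=1$. Put
\[
u_z=u(z,\cdot+i\delta_1|z|^m),\qquad U=\sup_{|z|\leq\kappa}\|u_z\| .
\]

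\begin{prop}\label{orth}
We have $M_2\preceq CU$.
\end{prop}

\begin{proof}
Fix $\zeta,\eta$, a window $|\phi|\leq\omega_y$ on $A_2$, and a central functional $\ell$ of frequency $\tau$. We shall estimate $\ell(\cR[\phi])$ by pairing the equation with an anti-CR function.

\emph{Step 1: the amplitude.} For $z\in A_2$ put
\[
\mathcal N(z)=\int_{-\delta}^\delta e^{i\tau\psi(z,v,0)}\,\dd v,\qquad
\mathcal N_0(x)=\int_{-\delta}^\delta\frac{\dd v}{1+\Lambda\hat B(x,v)} .
\]
The ratio $\hat B/v^2$ increases with $|v|$. Hence $\mathcal N_0$, $\int e^{-\tau B}\dd v$ and $\int e^{-\tau B/2}\dd v$ are all comparable to the length of $\{|v|\leq\delta,\ \Lambda\hat B\leq1\}$, with constants independent of $\beta,\delta$. By Lemma \ref{phase}, $\mathcal N=\int e^{-\tau B}\dd v+O(\beta)\mathcal N_0$, so $|\mathcal N(z)|\geq c\,\mathcal N_0(|z|)$. Thus $\phi_1=\phi/\mathcal N$ is holomorphic, and
\begin{equation}\label{phi1}
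|\phi_1|\leq C\omega_y/\mathcal N_0\leq C_\delta\,\omega_y\,(1+\Lambda|z|^m).
\end{equation}
By \eqref{mod}, $\mathcal N_0(x)$ and $\mathcal N_0(x')$ are comparable when $x$ and $x'$ are.

\emph{Step 2: Green's formula.} On $\mathcal H_Z$, the function $z_*=ze^{-2i\alpha}$ depends only on $\tilde z$. Consider the piece of $\mathcal H_Z$ where $\tilde z=\bar z$, $|z|\leq\kappa$ and $|\arg z-\theta_\zeta|\leq\delta$. On it $\im t$ is comparable to $\rho(z,w)$, so it is positive for $Z\in\cV$, by \eqref{areal} and \eqref{depth}. The equation reads
\[
\dd\Big(u\,\phi_1(z_*)\frac{\dd z_*}{z_*}\Big)=-2i\,\Xi,\qquad
\Xi=J\,F\big(z,H(z,Z+\psi)\big)\,\phi_1(ze^{-2i\alpha})\,\dd z\wedge\dd\alpha .
\]
So the integral of $\Xi$ over this piece is a boundary term.

The vertex does not contribute, and the arc $|z|=\kappa$ is negligible by \eqref{depth}. On the two rays, \eqref{H} gives
\[
t=Z^\flat+i\varphi_0(z)+\overline{a_{\theta_\zeta}z^m}+o(1)|z|^m .
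\]
By \eqref{supp}, $t-Z-i\delta_1|z|^m$ then lies in a fixed upward cone and has modulus at least $c\delta^m|z|^m$. Lemma \ref{comp} and \eqref{phi1} yield
\begin{equation}\label{green}
\Big\|\int\Xi\Big\|\preceq CU\int_0^\kappa\omega_y(x)(1+\Lambda x^m)e^{-c\Lambda x^m}\frac{\dd x}x\leq CU .
\end{equation}

\emph{Step 3: change of contour.} The two rays lie in the complex curves $\tilde z=ze^{-2i(\theta_\zeta\pm\delta)}$, on which the holomorphic $2$-form $\Xi$ restricts to zero. These curves have equations $\alpha=\alpha_\pm(z,Z)=\pm\delta+o(1)$. Put $v_\pm(x)=\theta_\zeta\pm\delta-\arg\gamma_\zeta(x)$. For $r,s\in[0,1]$ and each sign, set
\[
z_s=\gamma_\zeta(x)e^{isrv_\pm(x)},\qquad
\alpha_s=r\alpha_\pm(z_s,Z)+s\big(\alpha^{\R}(z_1,Z)-r\alpha_\pm(z_1,Z)\big).
\]
For $s=1$ this parametrises the piece of Step 2. The two halves agree at $r=0$, and the edges $r=1$ stay in the two complex curves.

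Item 2 of Lemma \ref{phase} applies with $v=rv_\pm$. It shows that the homotopy projects into $\Omega$, and that its part $x=\kappa$ contributes negligibly. By Stokes' theorem, \eqref{green} therefore also holds for $s=0$. In other words, $\|I\|\preceq CU$, where
\[
I(Z)=\int_{\gamma_\zeta}\int_{-\delta}^\delta F\big(z,H(z,Z+\psi(z,\alpha,Z))\big)\,a(z,v,Z)\,\dd v\,\dd z .
\]
Here $\alpha=|v|\alpha_\pm/\delta=v(1+o(1))$ for $\pm v\geq0$, and $a=J\phi_1(ze^{-2i\alpha})\,\partial_v\alpha$.

\emph{Step 4: the main term.} For $z\in A_1$ and $|Z|<30h$, Cauchy's estimates give
\[
\psi(z,\alpha,Z)=(1+o(1))\psi(z,v,0),\qquad
|a-\phi_1(z)|\leq C(\delta/\beta+o(1))\,\omega_y/\mathcal N_0 .
\]
In this step $C$ does not depend on $\delta$. Let $\Gamma$ bound the $1/\Lambda$-neighbourhood of $\{\im\xi\geq|\xi|/2,\ |\xi|\leq\kappa/10\}$. The values of $\psi$ lie in a narrower and shorter cone, so $|\xi-\psi|\geq c(1/\Lambda+\hat B)$ on $\Gamma$. Cauchy's formula gives
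\[
I(Z)=\frac1{2\pi i}\int_\Gamma\cR[k_\xi(\cdot,Z)](Z+\xi)\,\dd\xi,\qquad
k_\xi=\int_{-\delta}^\delta\frac{a\,\dd v}{\xi-\psi(z,\alpha,Z)} .
\]
Put $k^0_\xi(z)=\phi_1(z)\int_{-\delta}^\delta(\xi-\psi(z,v,0))^{-1}\dd v$. On $A_1$,
\[
|k_\xi^0|\leq C\Lambda\omega_y,\qquad|k_\xi-k^0_\xi|\leq C(\delta/\beta+o(1))\Lambda\omega_y .
\]
By \eqref{leib} and item 3 of Lemma \ref{norm}, replacing $k_\xi$ by $k^0_\xi$ changes $\ell(I)$ by at most $C(\delta/\beta+o(1))M_1$, up to a negligible term. By items 2 and 3 of the same lemma, for $\xi\in\Gamma$ and admissible $g$,
\[
|\ell(g(\cdot+\xi))-e^{i\tau\xi}\ell(g)|\preceq C\eps e^{-c\Lambda|\xi|}\|g\| .
\]
Finally $\frac1{2\pi i}\int_\Gamma e^{i\tau\xi}k^0_\xi\,\dd\xi=\phi_1\mathcal N=\phi$. We obtain
\[
|\ell(I)-\ell(\cR[\phi])|\preceq C(\delta/\beta+o(1)+\eps)M_1 .
\]
Non-central functionals are negligible, so $M_2\preceq C_\delta U+C(\delta/\beta+o(1)+\eps)M_1$. By item 1 of Proposition \ref{inv} and the order in which the parameters are chosen, the last term can be absorbed.
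\end{proof}

\section{The Szeg\H{o} and Bergman projectors on general domains}\label{s5}

\subsection{Analyticity at equisingular points}\label{s51}

\begin{theorem}\label{local}
Let $0\in X$ be equisingular, and let $F$ be holomorphic on $\Omega$ near $0$. Suppose that $Lu=Jf$ for small $z,t$ with $\im t>0$, where $u$ is smooth and holomorphic in $t$, and $J$ is analytic with $J(0)\neq0$. Then $F$ extends holomorphically to a neighbourhood of $0$.
\end{theorem}

\begin{proof}
We may assume $J(0)=1$. We show that the supremum $U$ is reached at distance $O(\Lambda^{-1/m})$ from the axis, and then we rescale.

\emph{Step 1: localisation.} We claim that
\begin{equation}\label{loc}
\|u_{z_0}\|\preceq Ce^{-c\Lambda|z_0|^m}U .
\end{equation}
For $|z_0|\geq\kappa/4$ the left side is negligible. For $0<|z_0|\leq\kappa/4$, take $Q$ from Lemma \ref{peak}. Define $t(z)$ on $\Delta_{z_0}$ by requiring that $t(z_0)=Z+i\delta_1|z_0|^m$ and that $t-i\varphi(z,\bar z,t)-\overline{Q(z)}$ be constant. Then $\partial_z[u(z,t(z))]=Jf$, so
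\begin{equation}\label{pomp}
u_{z_0}(Z)=\mathop{\rm mean}_{z\in\partial\Delta_{z_0}}u(z,t(z))-\frac1\pi\int_{\Delta_{z_0}}\frac{(Jf)(z,t(z))}{\bar z-\bar z_0}\,\dd{\rm area}(z).
\end{equation}
We have $|t(z)-Z|\leq C|z_0|^m$ and $\im(t(z)-Z)\geq(\delta_1-o(1))|z_0|^m+c|z-z_0|^m$. This exceeds $\delta_1|z|^m$ on the circle, and $\frac14\delta_1|z|^m$ in the disc, by a fixed multiple of $|z_0|^m$. Lemma \ref{comp}, item 2 of Proposition \ref{inv} and Proposition \ref{orth} now give \eqref{loc}.

\emph{Step 2: reduction.} Suppose that, for some small enough $\eps,h$, we have $U\leq1$ for all large $N$. Then $M_2$ is bounded. By item 2 of Proposition \ref{inv}, the Taylor series of $zf(z,\cdot+\frac i4\delta_1|z|^m)$ at $ih$ has radius at least $d(ih)>h$, with bounds uniform in $z$. So, for small $z$, the function $zF(z,\cdot)$ extends boundedly to a fixed neighbourhood of $w=0$. By Hartogs' lemma $F$ extends across $0$.

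Otherwise there is a sequence of parameters $(\eps,h,N)$ along which $U\geq1$ and $\eps,h\to0$. We can take $N$ so large that all negligible terms tend to $0$. We derive a contradiction, passing to subsequences freely.

\emph{Step 3: rescaling.} By \eqref{loc} there are a point $z_0=O(\Lambda^{-1/m})$ and a central functional $\ell$ with $|\ell(u_{z_0})|\geq U/2$. Let $\tau$ be its frequency, $r=\tau^{-1/m}$, and
\[
\mathsf u(z)=U^{-1}\ell(u(rz,\cdot)),\qquad\mathsf f(z)=U^{-1}r\,\ell(f(rz,\cdot)).
\]
On each compact set, far enough along the sequence, Lemma \ref{norm} and item 3 of Proposition \ref{inv} give
\[
\|u(rz,\cdot)\|\leq Ce^{10\delta_1|z|^m}U,\qquad r\|f(rz,\cdot)\|\leq C(1+|z|^m)U,
\]
where $C$ does not depend on the compact set. Apply $\ell$ to $Lu=Jf$ and $\bar Lf=0$. With $D=\partial_z-\partial_z\varphi_0$, Lemma \ref{norm} shows that $D\mathsf u-\mathsf f$ and $D^*\mathsf f$ tend to $0$ locally uniformly. By ellipticity, $\mathsf u$ and $\mathsf f$ converge locally uniformly. The limits, denoted by the same letters, satisfy
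\[
D\mathsf u=\mathsf f,\qquad D^*\mathsf f=0,\qquad|\mathsf u|\leq Ce^{10\delta_1|z|^m},\qquad|\mathsf f|\leq C(1+|z|^m).
\]
By the choice of $z_0$ and item 2 of Lemma \ref{norm}, $\mathsf u\neq0$.

For any $z_1\neq0$, apply the Cauchy--Pompeiu formula on $\Delta_{z_1}$, as in \eqref{pomp}, to $\mathsf u\,e^{-\varphi_0+i\bar Q}$. This gives
\[
|\mathsf u(z_1)|\leq e^{-c|z_1|^m}\sup_{\Delta_{z_1}}|\mathsf u|+C|z_1|\sup_{\Delta_{z_1}}|\mathsf f| ,
\]
where $c$ does not depend on $\delta_1$. So $\mathsf u$ has polynomial growth. This contradicts Lemma \ref{liou}.
\end{proof}

\subsection{Failure along Treves curves}

\begin{prop}\label{neg}
Neither $S$ nor $P$ is regular on an open set which meets a Treves curve.
\end{prop}

\begin{proof}
Suppose the contrary. In this proof $z=x+iy$ is a holomorphic coordinate which is real on the curve. Choose the real coordinate $t$ to be constant along $\im\bar L$, and constant along $\re\bar L$ on $\{y=0\}$. With the same orientation of $t$ as before, the curve is $\{y=t=0\}$ and
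\[
2\bar L=\partial_x+i\partial_y+a(x,y,t)\partial_t,\qquad a(x,0,t)=0,\qquad\partial_ya=4\lambda\geq0 .
\]
The surface $\{t=0\}$ is not a complex curve. After moving the origin along the Treves curve, we thus have $a(x,y,0)=a_0(x,y)y^{m-1}$, with $a_0>0$ and $m\geq4$ even. Since $\lambda\geq0$, we have $|\partial_t\lambda|\leq C\sqrt\lambda$. Hence, for small complex $t$,
\begin{equation}\label{at}
|a(x,y,t)-a(x,y,0)|\leq C\big(|t||y|^{m/2}+|t|^2|y|\big).
\end{equation}

\emph{Step 1: the source.} Let $\phi(y)=a_0(0)y^m/m$. By a theorem of P\'olya \cite{Po}, the entire function $\mathcal N(\xi)=\int e^{-2\xi y-2\phi(y)}\dd y$ has infinitely many zeros, all purely imaginary. Fix a zero $\xi_0$, and $\nu>|\xi_0|$ with $\mathcal N(\pm i\nu)\neq0$. Fix $A$ so large that
\begin{equation}\label{nonzero}
\int e^{-A|z|^m-i\xi_0x-\xi_0y-\phi(y)}\,\dd x\,\dd y\neq0 .
\end{equation}
Apply Proposition \ref{red} to $g=(t+iA|z|^m+i\rho)^{3/2}$. We obtain upper distributions with $Lu=J(f-g)$, and we normalise $J(0)=1$.

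By assumption $f$ is analytic away from $0$. So is $u$: locally it differs from an analytic function by the conjugate of a CR distribution, whose wave front set lies in $\{\tau<0\}$. Take $\kappa$ small enough that $\mathcal N(\pm i\nu)\neq0$ persists when $a_0(0)$ is replaced by $a_0(x,0)$, for $|x|\leq\kappa$.

\emph{Step 2: an extremal point.} Use the seminorms of Section \ref{s4} without the term $\frac1{100}$ in $d$, and with
\[
\Lambda=r^{-m},\qquad h=r^{m/2-1/4},\qquad N=r^{-m/2-1/4},\qquad\eps=r^{9/8},\qquad r\to0 .
\]
Items 1 and 2 of Lemma \ref{norm} remain valid, and $r\eps N\to\infty$. Let $v$ be one of $u,f,g$ or their $t$-derivatives, at a fixed $z$. Tempered growth gives
\begin{equation}\label{apriori}
|\ell_{j,Z}(v)|\leq\Lambda^C8^{j-N}e^{-c\eps j|Z/h-i|^2}.
\end{equation}
On $X$ we also have the explicit formula
\begin{equation}\label{source}
\ell_{j,Z}(g(z,\cdot))=(1+iA|z|^m/Z)^{3/2-j}\,\ell_{j,Z}(g(0,\cdot)),\qquad\|g(0,\cdot)\|\geq\Lambda^{-C}.
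\end{equation}
Let $c_2>0$ be small, $Y=(1+y^2/r^2)^{1/2}$, and
\[
U=\sup_{|z|\leq\kappa}e^{\nu|x|/r-c_2Y^{m/2}}\Big(Y^{m/2-1}\|u(z,\cdot)\|+r\|f(z,\cdot)\|+r\|g(z,\cdot)\|\Big)\geq\Lambda^{-C}.
\]
Choose a point $z_0=x_0+iy_0$ and a functional $\ell$ for which one of the three terms is at least $U/4$. By \eqref{apriori}, $\ell$ is central, $\tau/\Lambda\to1$, and $Y_0^{m/2}\leq C/r$, where $Y_0=Y(z_0)$. In particular $y_0\to0$. Analyticity away from $0$ and item 1 of Lemma \ref{norm} give $|z_0|\leq\kappa/2$.

\emph{Step 3: rescaling.} Apply $\ell$ to the equations, and rescale $z$ near $z_0$ by $r_0=rY_0^{1-m/2}$. By \eqref{at}, \eqref{apriori} and Lemma \ref{norm}, the operator $r_0a\partial_t$ can be replaced by $ir_0\tau a(x,y,0)$. The relative error is $O(\eps Y_0^{m/2}+r^{3/4}Y_0)$, which tends to $0$. After normalisation we obtain, as in Theorem \ref{local}, a non-zero limit $(\mathsf u,\mathsf f,\mathsf g)$. By \eqref{source}, $\mathsf g=0$ unless $z_0/r$ is bounded.

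If $Y_0\to\infty$, we multiply by $e^{ir_0\tau a(x_0,y_0,0)x}$ before taking the limit. The limit solves $D\mathsf u=\mathsf f$ and $D^*\mathsf f=0$ for a weight $cy^2$, with $c$ in a fixed compact subset of $(0,\infty)$. It grows at most like $e^{mc_2|y|}$. For small $c_2$ this contradicts Lemma \ref{liou}.

If $Y_0$ is bounded, we centre at $(x_0,0)$ and use the scale $r$. Then $D\mathsf u=\mathsf f-\mathsf g$ and $D^*\mathsf f=0$ for the weight $\phi$, with $a_0$ evaluated at the limit of $z_0$. The growth in $y$ is at most $e^{C|y|^{m/2}}$. Take the Fourier transform in $x$. The second equation gives $\hat{\mathsf f}=E(\xi)e^{-\xi y-\phi}$ for some $E$. Integrating the first against $e^{-\xi y-\phi}$ gives
\begin{equation}\label{four}
E(\xi)\,\mathcal N(\xi)=\int\hat{\mathsf g}(\xi,y)\,e^{-\xi y-\phi(y)}\,\dd y .
\end{equation}

If $x_0/r\to\pm\infty$, the limit is $O(e^{\mp\nu x})$ and $\mathsf g=0$. Then \eqref{four} holds in the sense of distributions on the line $\im\xi=\pm\nu$, where $\mathcal N$ has no zero, so $E=0$.

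If $x_0/r$ is bounded, we centre at $0$. The limit is $O(e^{-\nu|x|})$, so \eqref{four} is an identity of holomorphic functions for $|\im\xi|<\nu$. By \eqref{source}, $\mathsf g$ is a multiple of $e^{-A|z|^m}$. Evaluating at $\xi_0$ and using \eqref{nonzero}, we get $\mathsf g=0$, and then $E=0$.

In both cases $\mathsf f=\mathsf g=0$. So $\hat{\mathsf u}$ is a multiple of $e^{\xi y+\phi}$, and the growth bound forces $\mathsf u=0$. This is a contradiction.
\end{proof}

\subsection{The locus of analytic regularity}

\begin{theorem}\label{main}
Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain with real-analytic boundary $X$, and let $\cT$ be the closure of the union of its Treves curves. There is a finite set $\mathcal F\subset W\setminus\cT$ with the following properties.
\begin{enumerate}
\item The Szeg\H{o} and Bergman projectors are regular on $X\setminus(\cT\cup\mathcal F)$.
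\item Neither projector is regular on any open set which meets $\cT$.
\item The set $\mathcal F$ contains no point near which $X$ has a transverse symmetry.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the set of points of $X\setminus\cT$ which are not equisingular. Proposition \ref{finite} gives its finiteness and item 3. Item 2 is Proposition \ref{neg}.

Let $G$ be analytic near an equisingular point. Proposition \ref{red} gives an upper $u$ with $Lu=J(f-g)$, where $g$ is analytic. Add to $u$ an analytic solution of $Lv=Jg$. Then $Lu=Jf$ on $X$, hence also for $\im t>0$ by uniqueness of boundary values. By Theorem \ref{local}, $F$ extends holomorphically, and so does $SG$ or $PG$.
\end{proof}

\section{Some applications}\label{s6}

\subsection{The kernel and the operator $\bar\partial_b$}

\begin{prop}
Let $V=X\setminus(\cT\cup\mathcal F)$. The Szeg\H{o} kernel is real-analytic on $V\times V$ away from the diagonal. If $G\in L^2(X)$ and $\bar\partial_bG$ is real-analytic near a point of $V$, then so is $(1-S)G$.
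\end{prop}

\begin{proof}
Let $p\neq p'$ lie in $V$, and let $V_p,V_{p'}$ be small disjoint neighbourhoods. For $G\in L^2(V_{p'})$, the function $SG$ is analytic near $p$. By Baire's theorem, it extends to a fixed complex neighbourhood of $p$ with a bound $C\|G\|_2$. By self-adjointness, the same holds with the two variables exchanged. Near $(p,p')$, the derivatives of order $k$ of the kernel in either group of variables thus have $L^2$ norm at most $C^{k+1}k!$. Each of these two estimates excludes from the analytic wave front set all covectors with a non-zero component in the corresponding group. So the kernel is analytic.

For the second claim, the Cauchy--Kovalevskaya theorem gives locally $(1-S)G=g-f$, with $g$ analytic and $f$ a CR function. This function is in the range of $\bar\partial_b^*$. The proofs of Proposition \ref{red} and Theorem \ref{main} then show that $f$ is analytic.
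\end{proof}

\subsection{Domains with a transverse symmetry}

\begin{prop}
Suppose that $X$ has a transverse symmetry near each point of $W$. The following are equivalent: $S$ is regular on $X$; $P$ is regular on $X$; $X$ has no Treves curve; $\dim W\leq1$.
\end{prop}

\begin{proof}
The first three conditions are equivalent by Theorem \ref{main}. If $\dim W=2$ there are Treves curves, as in the proof of Proposition \ref{finite}. If $\dim W\leq1$, then $W$ is locally a finite union of orbits of the symmetry, and these are transverse.
\end{proof}

This applies to every circular domain whose boundary is transverse to the radial direction. It also applies to
\[
\{|w|^2+(\re z)^4+(\im z)^6<1\},
\]
for which $W$ is the circle $\{z=0\}$. Here the Szeg\H{o} kernel is analytic off the diagonal, although the homogeneous model at each point of $W$ is the counterexample $\im w=(\re z)^4$ of Christ and Geller.

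\end{document}
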